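\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\XNLP}{\mathrm{XNLP}}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\QP}{\mathrm{QP}}
\newcommand{\SUBEXP}{\mathrm{SUBEXP}}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Approximating Bandwidth within Any Constant Factor\\ is XNLP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\bw(G)$ denote the bandwidth of an $N$-vertex graph $G$. Bodlaender, Groenland, Nederlof and Swennenhuis proved that deciding whether $\bw(G)\le b$ is $\XNLP$-complete with $b$ as parameter. We prove that, for every constant $R$, it is already $\XNLP$-complete to distinguish $\bw(G)\le b$ from $\bw(G)>Rb$, even for caterpillars of maximum degree three. Under the Exponential Time Hypothesis, the same reduction excludes fixed parameter algorithms with ratio $o(\sqrt b)$. It also excludes polynomial time algorithms with ratio $o(\log N/\log\log N)$, unless $\NP$ has subexponential time algorithms. This improves on the bound $\Omega(\sqrt{\log N/\log\log N})$ of Dubey, Feige and Unger, and matches the algorithm of Feige and Talwar for caterpillars up to a constant factor.
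\end{abstract}

\section{Introduction}
\label{section:introduction}

Since the 1970s, {\sc Bandwidth} has been a standard example of a problem that stays hard on very simple graphs. The task is to order the vertices of a graph so that the ends of each edge are at most $b$ places apart. The problem is $\NP$-complete~\cite{Papadimitriou76}, even for caterpillars with hairs of length at most three~\cite{Monien86}. For fixed $b$ it can be solved in time $O(N^{b+1})$ on $N$-vertex graphs~\cite{Saxe80}, and Dregi and Lokshtanov~\cite{DregiL14} showed that time $f(b)N^{o(b)}$ is impossible under the Exponential Time Hypothesis (ETH). Its parameterized complexity was settled by Bodlaender, Groenland, Nederlof and Swennenhuis~\cite{BGNS}. They proved that {\sc Bandwidth}, again on caterpillars with hairs of length at most three, is complete for the class $\XNLP$ of Elberfeld, Stockhusen and Tantau~\cite{ElberfeldST15}.

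One may hope to get around this hardness by approximation. Dregi and Lokshtanov~\cite{DregiL14} gave polynomial time algorithms with ratio $O(b^3)$ for caterpillars and $b^{O(b)}$ for trees. Recently, Chudnovsky, Lokshtanov and Nevo~\cite{CLN26} found a fixed parameter algorithm for all graphs, with a ratio that is doubly exponential in $b$. The known parameterized lower bounds do not say how far these ratios can be reduced, because the reductions behind them depend on filling the layout exactly. We know of no earlier result that excludes a fixed parameter algorithm for any constant ratio above one.

More is known for polynomial time. Building on work of Unger~\cite{Unger98}, Dubey, Feige and Unger~\cite{DubeyFU11} proved that every constant ratio is $\NP$-hard on caterpillars. They also proved that ratio $c\sqrt{\log N/\log\log N}$, for a small constant $c>0$, would give quasi-polynomial time algorithms for $\NP$. To our knowledge this is the strongest lower bound so far, also for general graphs (see the overview in~\cite{CLN26}). On the other side, Feige and Talwar~\cite{FeigeT09} achieve ratio $O(\log N/\log\log N)$ on caterpillars.

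\paragraph{Our contribution}
We strengthen the completeness theorem of~\cite{BGNS} from exact computation to approximation within any constant factor. The reduction (Theorem~\ref{theorem:reduction}) takes an $n$-vertex instance of {\sc Chained Multicolored Clique} with parameter $k$, and a desired gap $R$. It outputs a caterpillar of maximum degree three with $(nR)^{O(R)}$ vertices and target bandwidth $O(kR)$. Different choices of $R$ give the lower bounds in Table~\ref{table:results}. In particular, the last row shows that the ratio of Feige and Talwar is optimal up to a constant factor.

\begin{table}[htb]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|l|}
\hline
Time & Assumption & Excluded before & Excluded here & Theorem\\ \hline
$f(b)N^{O(1)}$ & $\XNLP\not\subseteq\FPT$ & $1$ \cite{BGNS} & every constant & \ref{theorem:xnlp}\\
$f(b)N^{o(b)}$ & ETH & $1$ \cite{DregiL14} & every constant & \ref{theorem:eth}\\
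$f(b)N^{O(1)}$ & ETH & $1$ \cite{DregiL14} & $o(\sqrt b)$ & \ref{theorem:eth}\\
$N^{O(1)}$ & $\NP\not\subseteq\QP$ & $c\sqrt{\log N/\log\log N}$ \cite{DubeyFU11} & $(\log N)^{1-\delta}$ & \ref{theorem:polytime}\\
$N^{O(1)}$ & $\NP\not\subseteq\SUBEXP$ & $c\sqrt{\log N/\log\log N}$ \cite{DubeyFU11} & $o(\log N/\log\log N)$ & \ref{theorem:polytime}\\ \hline
\end{tabular}
\caption{Approximation ratios that cannot be achieved for {\sc Bandwidth}. Here $\delta>0$ is any constant. All new bounds hold for caterpillars of maximum degree three.}
\label{table:results}
\end{table}

Unlike the caterpillars in~\cite{BGNS}, ours have long hairs. This is necessary: for each fixed hair length there is a constant factor approximation (see Subsection~\ref{subsection:xnlp}).

The proof has two steps. We first show that it is hard to fold two colored words onto a line so that different colors never meet, even if the blank letters of the words may be stretched by a large factor. We then represent each color by a length scale. A letter becomes a piece of caterpillar in which bundles of long hairs alternate with copies of a smaller hard instance. Letters of the same color can be interleaved. If letters of different colors overlap, then a bundle of the larger scale passes over an entire smaller instance and adds to its congestion. Each round of this construction multiplies the size by a polynomial, and $O(R)$ rounds give gap $R$.

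\paragraph{Related work}
Several ingredients have precedents. Forcing long hairs to pass over recursively built caterpillars is the idea behind the Cantor combs of Chung and Seymour~\cite{ChungS89}, and recursion is also used to build the gap in~\cite{Unger98,DubeyFU11}. Encoding a choice by the shift of one path along another appears in~\cite{DregiL14,BGNS}. Our hinge plays the role of Monien's turning point~\cite{Monien86}, and our placements are the path emulations of~\cite{BGNS} without the uniformity requirement. What we add is the folding problem and its encoding by scales. Together they keep the shifts exact in layouts whose bandwidth is far above the optimum.

\paragraph{Paper overview.}
Section~\ref{section:preliminaries} contains definitions and some simple lemmas. The two steps of the reduction are in Section~\ref{section:buildingblocks}. We derive the lower bounds in Section~\ref{section:applications} and list open problems in Section~\ref{section:conclusion}.

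\section{Preliminaries}
\label{section:preliminaries}

We fix notation in Subsection~\ref{subsection:basic}, state the results we use in Subsection~\ref{subsection:classes}, and collect facts on layouts in Subsection~\ref{subsection:layouts}.

\subsection{Basic notions}
\label{subsection:basic}

The set of integers from $p$ to $q$ is written $[p,q]$. A \emph{segment} is a closed bounded interval of real numbers. Logarithms are binary.

A \emph{$B$-layout} of a graph $G$ is an injection $\pi:V(G)\to\Z$ with $|\pi(x)-\pi(y)|\le B$ for all edges $xy$. The \emph{bandwidth} $\bw(G)$ is the least $B$ for which a $B$-layout exists. An algorithm has \emph{ratio} $\rho$ if it outputs a number between $\bw(G)$ and $\rho\cdot\bw(G)$.

A \emph{caterpillar} is a tree that consists of a path, the \emph{spine}, and pendant paths attached to it, the \emph{hairs}. In our constructions the spine has a first and a last vertex, and each spine vertex has at most one hair, so the maximum degree is at most three. To \emph{concatenate} caterpillars, we join the last spine vertex of each to the first spine vertex of the next.

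\subsection{The class $\XNLP$ and gap problems}
\label{subsection:classes}

A parameterized problem is in $\XNLP$ if a nondeterministic algorithm solves it simultaneously in time $f(k)n^{O(1)}$ and space $f(k)\log n$, where $n$ is the input size, $k$ is the parameter and $f$ is computable. Hardness refers to \emph{pl-reductions}, that is, parameterized reductions computable in space $f(k)+O(\log n)$. We study the following problem, where $\rho\ge1$ is a constant or a function of $b$.

\begin{verse}
{\sc $\rho$-Gap Bandwidth}\\
{\bf Input:} A graph $G$ and an integer $b$, with the promise that $\bw(G)\le b$ or $\bw(G)>\rho b$.\\
{\bf Parameter:} $b$.\\
{\bf Question:} Is $\bw(G)\le b$?
\end{verse}

For membership in $\XNLP$, an algorithm has to be correct on the inputs that satisfy the promise. For hardness, all outputs of the reduction have to satisfy it. The case $\rho=1$ is {\sc Bandwidth}. Our reduction starts from the next problem.

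\begin{verse}
{\sc Chained Multicolored Clique}\\
{\bf Input:} A graph on $n$ vertices, partitioned into \emph{layers} $V_1,\dots,V_r$, each of which is partitioned into $k$ \emph{classes}.\\
{\bf Parameter:} $k$.\\
{\bf Question:} Can we select one vertex from each class so that any two selected vertices in the same layer or in consecutive layers are adjacent?
\end{verse}

We assume throughout that $n\ge2$ and that no class is empty, as other instances are trivial. Thus $rk\le n$.

\begin{theorem}[Bodlaender et al.~\cite{BGNS}]
\label{theorem:known}
{\sc Chained Multicolored Clique} is $\XNLP$-complete, and {\sc Bandwidth} belongs to $\XNLP$. Every $\XNLP$-hard problem is $\mathrm W[t]$-hard for all $t$.
\end{theorem}

We write $\QP=\mathrm{DTIME}(2^{(\log n)^{O(1)}})$ and $\SUBEXP=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$. By the sparsification lemma~\cite{IPZ01}, ETH implies that for some $\delta_0>0$, {\sc 3-Sat} with $m$ clauses cannot be solved in time $O(2^{\delta_0m})$. The following reduction is standard.

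\begin{lemma}
\label{lemma:sat}
From a 3-CNF formula with $m$ clauses and an integer $k\ge1$, one can compute an equivalent instance of {\sc Chained Multicolored Clique} with parameter $k$ and at most $k\,8^{\lceil m/k\rceil}$ vertices, in time polynomial in this bound.
\end{lemma}

\begin{proof}
Split the clauses into $k$ groups of size at most $\lceil m/k\rceil$. There is one layer, with a class for each group. The class consists of the assignments to the variables of the group that satisfy the group. Two assignments are adjacent if they agree on their common variables.
\end{proof}

\subsection{Preliminary results on layouts}
\label{subsection:layouts}

Given a $B$-layout $\pi$, the \emph{hull} of a subgraph $H$ is the smallest segment containing $\pi(V(H))$. We say that $H$ \emph{covers} the points of its hull.

\begin{lemma}
\label{lemma:hull}
Let $\pi$ be a $B$-layout and let $H$ be a connected subgraph with $t$ vertices.
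\begin{enumerate}
\item The hull of $H$ has length at least $t-1$ and at most $B(t-1)$.
\item If $H$ covers $c$, then $H$ has a vertex $x$ with $c\le\pi(x)<c+B$. Hence no point is covered by more than $B$ vertex-disjoint connected subgraphs.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from injectivity and connectivity. For the second, either a vertex of $H$ lies at $c$, or an edge of $H$ has one end on each side of $c$, and then we take its right end. There are only $B$ integers available for $\pi(x)$.
\end{proof}

A \emph{placement} of $G$ is a map $V(G)\to\Z$ under which adjacent vertices are at distance at most one. Its \emph{load} is the largest number of vertices with the same image.

\begin{lemma}
\label{lemma:placement}
If $G$ has a placement of load $L$, then $\bw(G)<2L$.
\end{lemma}

\begin{proof}
Order the vertices by their images, breaking ties arbitrarily.
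\end{proof}

\begin{lemma}
\label{lemma:walk}
Let $I$ be a set of $t$ consecutive integers and let $p,q\in I$. There is a sequence of $3t$ elements of $I$ from $p$ to $q$ in which consecutive terms differ by at most one and every element of $I$ occurs exactly three times.
\end{lemma}

\begin{proof}
Walk from $p$ to $\min I$, then to $\max I$, and then to $q$. Each element is visited between one and three times. Repeat terms to make all counts equal to three.
\end{proof}

\section{Building Blocks}
\label{section:buildingblocks}

In Subsection~\ref{subsection:folding} we reduce {\sc Chained Multicolored Clique} to a problem on words. In Subsection~\ref{subsection:caterpillars} we turn the words into a caterpillar.

\subsection{Folding colored words}
\label{subsection:folding}

Our alphabet consists of the \emph{colors} $1,\dots,7$ and the \emph{blank} $*$. A \emph{pattern} is a pair $(u,v)$ of words over this alphabet, both starting with a color. By a \emph{letter} we mean an occurrence of a symbol in $u$ or $v$.

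An \emph{$M$-folding} of a pattern is a map $\varphi$ from its colored letters to $\Z\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item[(F1)] The first letters of $u$ and $v$ are both mapped to $1$.
\item[(F2)] Letters of different colors have different images.
\item[(F3)] If two colored letters $x,y$ of one word have $j\ge0$ blanks and nothing else between them, then $|\varphi(x)-\varphi(y)|\le\max\{1,Mj\}$.
\end{enumerate}
A \emph{tight folding of width $K$} maps all letters, including the blanks, to positive integers. It satisfies (F1) and (F2), the images of consecutive letters differ by at most one, and each integer is the image of at most $K$ letters. Note that a blank may share its image with any letter.

\begin{proposition}
\label{proposition:folding}
Given an instance of {\sc Chained Multicolored Clique} and an integer $M\ge2$, one can compute in space $O(\log(nM))$ a pattern of length between $n$ and $O(M^2n^6)$ such that:
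\begin{enumerate}
\item if the instance has a solution, then the pattern has a tight folding of width $12k$;
\item if the pattern has an $M$-folding, then the instance has a solution.
\end{enumerate}
\end{proposition}

\begin{proof}
The intuition is as follows. The word $u$ is a tape, and $v$ describes the movement of a head that writes two symbols, $\alpha=6$ and $\beta=7$, on this tape. No cell may receive both symbols. The head makes one nondeterministic jump for each class, and the offset after the jump encodes the selected vertex.

Number the vertices $1,\dots,n$. Let $\gamma(x)=2nx^2+x$ and $Q=\gamma(n)$. The values of $\gamma$ form a Sidon set:
\begin{equation}
\label{eq:sidon}
\text{if $x\ne y$ and $\gamma(x')-\gamma(y')=\gamma(x)-\gamma(y)$, then $x'=x$ and $y'=y$.}
\end{equation}
Indeed, reducing modulo $2n$ gives $x'-y'=x-y$. Then $x'^2-y'^2=x^2-y^2$, and so $x'+y'=x+y$.

\paragraph{The tape}
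A \emph{conflict} is a pair $x<y$ of nonadjacent vertices from different classes whose layers are equal or consecutive. It belongs to the later of these layers. We make a list of \emph{stations}: for $i=1,\dots,r$, we list first the classes of layer $i$ and then its conflicts. Let $z$ be the number of stations, and put
\[
Z=15MQ,\qquad T=(z+1)Z .
\]
The $t$th station has \emph{address} $tZ$. We write $a(C)$ and $a(x,y)$ for the addresses of a class and of a conflict. For a class $C$ of layer $i$, let $a^*(C)$ be the address of the last station of layer $\min\{i+1,r\}$.

The tape has cells $1,\dots,T$ with initial contents $f_1,\dots,f_T$. We put $f_g=\beta$ if $g=a(C)+t$ for a class $C$ and an integer $t$ with $|t|\le7MQ$ and $t\notin\gamma(C)$. All other $f_g$ are blank.

\paragraph{The program}
The head starts at cell $1$. A \emph{move} takes it one cell to the left or right. A \emph{jump} displaces it by an amount that the program does not specify. The \emph{nominal position} of the head is the cell where it would be if all jumps had displacement zero. The \emph{offset} is the actual position minus the nominal position, so it changes only at jumps.

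The head first moves right to $a(C_1)-1$, where $C_1$ is the first class. It then makes a \emph{tour} for each class $C$, in the order of the list. All positions in the description of the tour are nominal.
\begin{enumerate}
\item At $a(C)-1$, jump.
\item Move right to $a^*(C)+1$. On the way, write $\alpha$ at $a(C)$. Also, for every conflict $x<y$, write $\alpha$ at $a(x,y)-\gamma(x)$ if $x\in C$, and write $\beta$ at $a(x,y)-\gamma(y)$ if $y\in C$.
\item If there is a next class $C'$, move left to $a(C')-1$.
\end{enumerate}
The positions at which a tour writes are distinct and lie in $[a(C),a^*(C)]$. So there is at most one write or jump between two moves, and every write directly follows a move to the right.

\paragraph{The two words}
Let $S$ be the word $4\,(1\,2\,3)^M\,5$, of length $\sigma=3M+2$, and let $\overline S$ be its reverse. Copies of $S$ and $\overline S$ are called \emph{blocks}. Put
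\[
u=S\,f_1\,S\,f_2\,S\cdots f_T\,S,
\]
and call its blocks $S_0,\dots,S_T$. Cell $g$ thus lies between $S_{g-1}$ and $S_g$.

The word $v$ starts with $S$. For each move of the program we append a \emph{separator}, followed by $S$ for a move to the right or $\overline S$ for a move to the left. The separator records what happens just before the move. It is the written symbol for a write, a run of $3(Q(\sigma+1)+1)$ blanks for a jump, and a single blank otherwise.

There are at most $n$ tours, each with at most $2T$ moves, and $T=O(Mn^5)$. This gives the bound on the length. The words can be output using a constant number of counters.

\begin{claim}
If the instance has a solution, then the pattern has a tight folding of width $12k$.
\end{claim}

\begin{proof}
Let $x_C$ be the vertex selected from $C$. Run the program so that the jump of $C$ sets the offset to $\gamma(x_C)\in[1,Q]$.

We check that no cell receives both $\alpha$ and $\beta$, counting its initial content. Each symbol is written within distance $Q$ of the address of its station, so different stations do not interfere. The symbol for a class $C$ is written at $a(C)+\gamma(x_C)$, which is initially blank. The symbols for a conflict $x<y$, with $x\in C$ and $y\in C'$, are written at
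\[
a(x,y)+\gamma(x_C)-\gamma(x)\qquad\text{and}\qquad a(x,y)+\gamma(x_{C'})-\gamma(y).
\]
These cells are initially blank, as $Z-Q>7MQ$. By~\eqref{eq:sidon} they coincide only if $x_C=x$ and $x_{C'}=y$, which is not the case in a solution.

Map the $i$th letter of $u$ to $i$, so that $f_g$ is mapped to $g(\sigma+1)$. Map the first block of $v$ onto $S_0$, and map the block of each move onto the block of $u$ that the head crosses. Map each one-letter separator to the image of the current cell. The jump of $C$ connects two cells in $[a(C)-1,a(C)-1+Q]$. The images of the cells in this range span $Q(\sigma+1)+1$ integers. By Lemma~\ref{lemma:walk}, the blanks of the jump can lead from the old cell to the new cell while using each of these integers three times. This is a tight folding.

The word $u$ and the part of $v$ before the first jump each use an integer at most once. A tour uses an integer at most five times. The tour of $C$ stays between the cells $a(C)-1$ and $a^*(C)+1+Q$, so tours whose layers differ by two or more use disjoint sets of integers. The width is therefore at most $2+5\cdot2k\le12k$.
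\end{proof}

For the converse, let $\varphi$ be an $M$-folding. Any three consecutive letters of a block have distinct colors. By (F2) and (F3), each block is thus mapped monotonically onto $\sigma$ consecutive integers. Call it \emph{forward} if its $4$ is to the left of its $5$, and \emph{backward} otherwise.

\begin{claim}
\label{claim:overlap}
Two blocks whose images share two consecutive integers have the same image and the same orientation.
\end{claim}

\begin{proof}
Read from left to right, two consecutive integers in a forward block carry the colors $41$, $12$, $23$, $31$ or $35$. In a backward block they carry the reverse of one of these pairs. The two sets of pairs are disjoint, so the orientations agree. If the images were different, then the left end of one block would fall on a letter of the other block that is not its left end. This violates (F2), as $4$ and $5$ each occur only once in a block.
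\end{proof}

For $g\in[1,T]$, let $p_g^-$ be the image of the last letter of $S_{g-1}$, and let $p_g^+$ be the image of the first letter of $S_g$. We call these the \emph{posts} of cell $g$.

\begin{claim}
\label{claim:frame}
All blocks of $u$ are forward, and $1\le p_g^+-p_g^-\le M$ for all $g$. Moreover, every block with an end letter mapped into $[p_1^--M,\,p_T^++M]$ has the same image as a block of $u$.
\end{claim}

\begin{proof}
The block $S_0$ starts at $1$ and avoids $0$, so it is forward. Suppose that $S_{g-1}$ is forward. By (F3) and $M\ge2$ we have $|p_g^+-p_g^-|\le M$. The integers in $[p_g^--M,p_g^-]$ carry colors other than $4$, so $p_g^+>p_g^-$. If $S_g$ were backward, its image would contain $p_g^--1$ and $p_g^-$, contradicting Claim~\ref{claim:overlap}. The first statement follows by induction.

For the second statement, take the $M+2$ letters at the given end of the block. Since $\sigma=3M+2$, their images lie between the first letter of $S_0$ and the last letter of $S_T$. At most $M-1$ integers lie between two consecutive blocks of $u$. Hence one of the $M$ inner images lies in some $S_g$, and then so does one of its two neighbors. Now apply Claim~\ref{claim:overlap}.
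\end{proof}

A block of $v$ \emph{arrives at} cell $g$ if it has the image of a block of $u$ and its last letter is on a post of $g$. It \emph{departs from} $g$ if the same holds with its first letter. By (F2), a copy of $S$ that departs from $g$ has the image of $S_g$, and so it arrives at $g+1$ if $g<T$. Likewise, a copy of $\overline S$ that departs from $g$ arrives at $g-1$ if $g>1$. The first block of $v$ starts at $1$ and avoids $0$, so it arrives at cell $1$.

\begin{claim}
\label{claim:step}
Let $X$ be a block of $v$ that arrives at $g$, and let $X'$ be the next block of $v$.
\begin{enumerate}
\item If the separator between them is one letter, then $X'$ departs from $g$.
\item If the separator is a jump and $6MQ<g\le T-6MQ$, then $X'$ departs from a cell $g'$ with $|g'-g|\le6MQ$.
\item If the separator is $\alpha$ or $\beta$, then it is mapped to $p_g^-+1$. So is $f_g$, if $f_g=\beta$.
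\end{enumerate}
\end{claim}

\begin{proof}
In the first case, $X'$ starts within distance $M$ of a post of $g$. By Claim~\ref{claim:frame}, it has the image of a block of $u$. All ends of blocks of $u$ other than the posts of $g$ are at distance at least $\sigma-1>M$ from these posts. So $X'$ starts on a post of $g$.

In the second case, the separator has at most $6Q(\sigma-1)$ blanks, so $X'$ starts within distance $6MQ(\sigma-1)$ of a post of $g$. Posts of cells $g$ and $g'$ are at distance at least $|g-g'|(\sigma-1)$. Hence $X'$ starts in $[p^+_{g-6MQ},\,p^-_{g+6MQ}]$, and Claim~\ref{claim:frame} applies again.

In the third case, $X$ is a copy of $S$, because writes follow moves to the right. So $X$ ends at $p_g^-$. The integers $p_g^--1$ and $p_g^-$ carry the colors $3$ and $5$, which leaves only $p_g^-+1$ for the separator. The same argument applies to $f_g$.
\end{proof}

By Claim~\ref{claim:step}, the word $v$ follows a run of the program in which no cell receives both $\alpha$ and $\beta$, as long as the head keeps away from the ends of the tape. We show by induction over the tours that it does, and that the offset during the tour of $C$ is $\gamma(x_C)$ for some $x_C\in C$.

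Before the jump of $C$, the offset is in $[0,Q]$. The head is then at a cell in $[Z-1,zZ+Q]$, so the second part of Claim~\ref{claim:step} applies. The new offset $t$ satisfies $|t|\le Q+6MQ\le7MQ$. The head next writes $\alpha$ at $a(C)+t$, so this cell does not initially contain $\beta$. Therefore $t=\gamma(x_C)$ for some $x_C\in C$. The rest of the tour stays in $[1,T]$, which completes the induction.

If two of the vertices $x_C$ formed a conflict $x<y$, then their tours would write $\alpha$ and $\beta$ in the cell $a(x,y)$. Hence these vertices form a solution.
\end{proof}

\subsection{From foldings to caterpillars}
\label{subsection:caterpillars}

The width in Proposition~\ref{proposition:folding} does not depend on $M$. This lets us choose $M$ after we have fixed the bandwidth that we want to exclude.

\begin{theorem}
\label{theorem:reduction}
Let $c_0=11664$. Given an instance of {\sc Chained Multicolored Clique} with $n$ vertices and parameter $k$, and an integer $R\ge1$, one can compute in time $(nR)^{O(R)}$ a caterpillar $G$ of maximum degree three, with between $n$ and $(nR)^{O(R)}$ vertices, such that for $b=c_0kR$:
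\begin{enumerate}
\item if the instance has a solution, then $\bw(G)\le b$;
\item if the instance has no solution, then $\bw(G)>Rb$.
\end{enumerate}
For each fixed $R$, the computation can be done in space $O(\log n)$.
\end{theorem}

\begin{proof}
We use the following numbers:
\[
K=12k,\quad D=9R,\quad W=27KD,\quad b=4W,\quad B=Rb,\quad M=20KB,\quad \lambda=12BW .
\]
Let $(u,v)$ be the pattern that Proposition~\ref{proposition:folding} gives for this $M$. We construct caterpillars $G_0,\dots,G_D$ and output $G=G_D$. The caterpillar $G_0$ is a single vertex. Suppose that $G_d$ has been constructed and has $s$ vertices. Put
\[
\ell_i=s\lambda^i\quad\text{and}\quad P_i=6K\ell_i\quad\text{for }i\in[1,8],\qquad \Lambda=P_8 .
\]
Each $P_i$ divides $\Lambda$. The caterpillar $G_{d+1}$ is built from the following parts.

\paragraph{Brushes}
A \emph{brush of length $\ell$} has a spine of $W$ vertices, called \emph{roots}, each with a hair of $\ell-1$ further vertices. A root together with its hair is a \emph{bristle}. A brush has a placement of load $W$ on $\ell$ consecutive integers, with all roots at one end.

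\paragraph{Units}
A \emph{unit of color $i\in[1,7]$} is the concatenation of five pieces: a link, a copy of $G_d$, a link, a brush of length $\ell_i$, and a link. Here a \emph{link} is a path with $3P_i$ vertices. The number of vertices of the unit is
\begin{equation}
\label{eq:unit}
9P_i+s+W\ell_i\le(54K+1+W)\ell_i\le2W\ell_i .
\end{equation}

\paragraph{Letter gadgets}
The gadget of a letter of color $i$ is the concatenation of $3\Lambda/P_i$ units of color $i$. The gadget of a blank is a path with $3\Lambda$ vertices. Each gadget has at least $3\Lambda$ and at most $W\Lambda$ vertices.

\paragraph{The hinge}
Concatenate the gadgets of the letters of $u$, and separately those of $v$. Add a brush of length $\Lambda$, the \emph{hinge}. Join its first root to the first spine vertex of the caterpillar for $u$, and its last root to the first spine vertex of the caterpillar for $v$. The result is $G_{d+1}$. Its spine runs backwards through $u$, along the hinge, and forwards through $v$.

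\medskip
The bristles of $G_{d+1}$ are those of the new brushes and those of all copies of $G_d$. They are pairwise vertex-disjoint paths.

We have $|V(G_{d+1})|\le(|u|+|v|+1)\cdot6KW\lambda^8\cdot s$. As $k\le n$, the factor in front of $s$ is $(nR)^{O(1)}$. This gives the bounds on size and time. If a caterpillar is represented by the list of its hair lengths, then $G_{d+1}$ can be output from $G_d$ and the pattern with a constant number of counters. For fixed $R$, we thus compose a constant number of logspace computations.

\begin{claim}
\label{claim:yes}
If the pattern has a tight folding of width $K$, then each $G_d$ has a placement of load at most $W+27Kd$.
\end{claim}

\begin{proof}
This is clear for $d=0$. Assume it for $G_d$, and let $\varphi$ be the tight folding. For $c\ge0$, let \emph{region $c$} be $[c\Lambda,(c+1)\Lambda-1]$. Place the hinge in region $0$, with its roots at $\Lambda-1$. The gadget of a letter $x$ will be placed in region $\varphi(x)\ge1$.

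First fix the images of the two spine ends of each gadget, inside its region, so that the edges between gadgets have length at most one. This is possible because consecutive letters have equal or neighboring regions. The first gadgets of $u$ and $v$ start at $\Lambda$, next to the roots of the hinge.

The gadget of a blank is placed by Lemma~\ref{lemma:walk}. It puts three vertices on each integer of its region.

Now consider a region that receives colored letters. There are at most $K$ of them, and they have the same color $i$. Divide the region into $\Lambda/P_i$ \emph{periods} of $P_i$ consecutive integers. For each colored letter, apply Lemma~\ref{lemma:walk} to the sequence of periods. This assigns the units of its gadget to periods so that each period gets three units, consecutive units get equal or neighboring periods, and the first and last units get the periods of the prescribed ends. Fix the images of the remaining spine ends of the units, inside their periods, so that the edges between units have length at most one.

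Each period now has at most $3K$ units. Divide it into $6K$ \emph{compartments} of $\ell_i$ consecutive integers, and give each unit two compartments of its own. Place the brush of the unit in one of them and its copy of $G_d$ in the other. The copy fits, because it is connected and has $s\le\ell_i$ vertices. Finally, place each link in its period by Lemma~\ref{lemma:walk}, with its ends at the required integers.

Each letter puts at most $27$ vertices of links or of a blank gadget on any integer. Apart from these, an integer is used by at most one brush or one copy of $G_d$. The load is therefore at most $27K+(W+27Kd)$.
\end{proof}

For the other direction, we first show that every brush crowds a long segment.

\begin{claim}
\label{claim:shadow}
Consider a $B$-layout of a brush of length $\ell\ge12BW$, with its first root at $p$. There is a segment of length $\ell/3$, at distance $BW$ from $p$, that is contained in the hulls of at least $W/2$ bristles.
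\end{claim}

\begin{proof}
All roots are within distance $BW$ of $p$. A bristle occupies $\ell$ distinct integers, so it has a vertex at distance at least $(\ell-1)/2$ from $p$. For at least $W/2$ bristles this vertex is on the same side of $p$, say on the right. These bristles cover all points from $p+BW$ to $p+BW+\ell/3$, because $BW+\ell/3\le5\ell/12\le(\ell-1)/2$.
\end{proof}

We fix such a segment for each brush and call it the \emph{shadow} of the brush. The claim applies to all our brushes, since $\ell_1\ge\lambda=12BW$.

\begin{claim}
\label{claim:no}
If the pattern has no $M$-folding, then in every $B$-layout of $G_d$, some point of the hull of $G_d$ is covered by at least $dW/2$ bristles.
\end{claim}

\begin{proof}
This is clear for $d=0$. Assume it for $G_d$, and consider a $B$-layout of $G_{d+1}$. The hull of each copy of $G_d$ contains a point covered by at least $dW/2$ bristles of that copy. If this point lies in the shadow of a brush outside the copy, we are done. So we may assume the following.
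\begin{quote}
$(\ast)$ No shadow of the hinge or of the brush of a unit contains the hull of another unit.
\end{quote}
We obtain a contradiction by constructing an $M$-folding.

For a colored letter $x$, let $I(x)$ be the hull of its gadget. We treat the hinge as one more letter $h$, with a color of its own, and let $I(h)$ be its shadow. Put $\varepsilon=\ell_8/3$, so that $\Lambda=18K\varepsilon$. All these segments have length at least $\Lambda/3\ge6\varepsilon$.

\emph{Step 1: if $x$ has color $i\in[1,7]$, then every segment $J\subseteq I(x)$ of length at least $\ell_{i+1}/3$ contains the hull of a unit of $x$.}
By Lemma~\ref{lemma:hull}, the gadget of $x$ has a vertex within distance $B$ of the midpoint of $J$. By~\eqref{eq:unit} and Lemma~\ref{lemma:hull}, the unit of this vertex has a hull of length at most $B(2W\ell_i-1)=\ell_{i+1}/6-B$. So this hull lies in $J$.

\emph{Step 2: if $x$ and $y$ have different colors, then $I(x)\cap I(y)$ contains no segment of length $\varepsilon$.}
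Suppose that it does. If one of the letters is $h$, then by Step~1 the shadow of the hinge contains the hull of a unit, contrary to $(\ast)$. Otherwise, let $x$ and $y$ have colors $i<j\le7$. Since $\varepsilon\ge\ell_{j+1}/3$, the intersection contains the hull of a unit of $y$, and hence the shadow of its brush. This shadow lies in $I(x)$ and has length $\ell_j/3\ge\ell_{i+1}/3$. By Step~1 it contains the hull of a unit of $x$, again contrary to $(\ast)$.

\emph{Step 3: the folding.}
The \emph{core} of $x$ is obtained from $I(x)$ by removing a piece of length $\varepsilon$ at each end. Cores have length at least $4\varepsilon$. By Step~2, cores of different colors are disjoint. Sort all cores by their left endpoints, and split the sorted list into maximal runs of one color. Number the runs by consecutive integers so that the run consisting of the hinge has number $0$. Let $\varphi(x)$ be the number of the run of $x$. Then (F2) holds, and no letter of the pattern is mapped to $0$.

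Suppose that $\varphi(y)-\varphi(x)=t+1$ with $t\ge0$. Take the core of $x$, one core from each of the $t$ runs in between, and the core of $y$. Consecutive cores in this sequence have different colors, so each lies entirely to the left of the next. The cores of $x$ and $y$ are thus at distance at least $4\varepsilon t$, and
\begin{equation}
\label{eq:distance}
\operatorname{dist}(I(x),I(y))\ge4\varepsilon t-2\varepsilon .
\end{equation}
In particular, $|\varphi(x)-\varphi(y)|\le1$ whenever $\operatorname{dist}(I(x),I(y))<2\varepsilon$.

The gadgets of two consecutive colored letters are joined by an edge, and $B<2\varepsilon$. This gives (F3) for $j=0$. If there are $j\ge1$ blanks between $x$ and $y$, then
\[
\operatorname{dist}(I(x),I(y))\le B(3\Lambda j+1)\le4B\Lambda j=72KB\varepsilon j .
\]
By~\eqref{eq:distance}, we get $|\varphi(x)-\varphi(y)|\le18KBj+3/2\le Mj$. So (F3) holds.

Finally, let $u_1$ and $v_1$ be the first letters of the two words. Each of $I(h)$, $I(u_1)$ and $I(v_1)$ is within distance $BW$ of the first root of the hinge. Their pairwise distances are thus at most $2BW<2\varepsilon$. Hence $\varphi(u_1)$ and $\varphi(v_1)$ lie in $\{-1,1\}$ and differ by at most one, so they are equal. After replacing $\varphi$ by $-\varphi$ if necessary, (F1) holds too. So $\varphi$ is an $M$-folding, a contradiction.
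\end{proof}

If the instance has a solution, then Proposition~\ref{proposition:folding} and Claim~\ref{claim:yes} give a placement of $G_D$ of load at most $W+27KD=2W$. By Lemma~\ref{lemma:placement}, $\bw(G_D)\le4W=b$.

If it has no solution, then the pattern has no $M$-folding. By Claim~\ref{claim:no}, any $B$-layout of $G_D$ would have a point covered by at least $DW/2>4RW=B$ vertex-disjoint bristles. This contradicts Lemma~\ref{lemma:hull}. Hence $\bw(G_D)>B=Rb$.
\end{proof}

\section{Applications}
\label{section:applications}

We now apply Theorem~\ref{theorem:reduction} with $R$ constant, with $R$ depending on the parameter, and with $R$ depending on the input size. In this section, $N$ is the number of vertices of the caterpillar.

\subsection{$\XNLP$-completeness of constant gaps}
\label{subsection:xnlp}

\begin{theorem}
\label{theorem:xnlp}
For every integer $R\ge1$, {\sc $R$-Gap Bandwidth} is $\XNLP$-complete, even for caterpillars of maximum degree three.
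\end{theorem}

\begin{proof}
Membership holds because {\sc Bandwidth} is in $\XNLP$. For hardness, note that for fixed $R$, Theorem~\ref{theorem:reduction} is a pl-reduction from {\sc Chained Multicolored Clique} whose outputs satisfy the promise. Now apply Theorem~\ref{theorem:known}.
\end{proof}

The Slice-wise Polynomial Space Conjecture (see~\cite{PilipczukW18,BGNS}) states that no $\XNLP$-hard problem can be solved simultaneously in time $n^{f(k)}$ and space $f(k)n^{O(1)}$, for computable $f$.

\begin{corollary}
For every constant $R\ge1$ and every $t$, {\sc $R$-Gap Bandwidth} is $\mathrm W[t]$-hard. Under the Slice-wise Polynomial Space Conjecture, it has no algorithm that uses time $N^{f(b)}$ and space $f(b)N^{O(1)}$, for computable $f$.
\end{corollary}

The degree bound in Theorem~\ref{theorem:xnlp} is best possible, as graphs of maximum degree two are trivial. The hair length cannot be bounded independently of $R$, unless $\XNLP\subseteq\FPT$. To see this, let $G$ have maximum degree $\Delta\ge1$ and hairs of length at most $h$. Placing the $i$th spine vertex and all its hairs at $i$ gives load at most $1+h\Delta$. Since $\bw(G)\ge\lceil\Delta/2\rceil$, Lemma~\ref{lemma:placement} yields a polynomial time algorithm with ratio $4h+1$.

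\subsection{Ratios that grow with the parameter}

\begin{theorem}
\label{theorem:eth}
Let $\rho(b)\ge1$ and $\eta(b)\ge1$ be functions with $\rho(b)^2\eta(b)=o(b)$. Under ETH, there is no function $f$ such that {\sc $\rho$-Gap Bandwidth} on caterpillars of maximum degree three can be solved in time $f(b)N^{\eta(b)}$.

In particular, no constant ratio can be achieved in time $f(b)N^{o(b)}$, and no ratio $o(\sqrt b)$ can be achieved in time $f(b)N^{O(1)}$.
\end{theorem}

\begin{proof}
Suppose that there is such an algorithm. Fix a large integer $b$, and put
\[
R=\lceil2\rho(b)\rceil,\qquad k=\lfloor b/(c_0R)\rfloor,\qquad b'=c_0kR .
\]
For large $b$ we have $k\ge1$, and hence $b/2\le b'\le b$.

Given a 3-CNF formula with $m$ clauses, apply Lemma~\ref{lemma:sat} with this $k$, and then Theorem~\ref{theorem:reduction} with this $R$. If the formula is satisfiable, then $\bw(G)\le b'\le b$. If not, then $\bw(G)>Rb'\ge\rho(b)b$. So the assumed algorithm decides satisfiability.

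As $b$, $k$ and $R$ are constants, the total time is $O(2^{cR\eta(b)m/k})$ for an absolute constant $c$. The quantity $R\eta(b)/k=O(\rho(b)^2\eta(b)/b)$ tends to zero as $b$ grows. For large enough $b$, we thus solve {\sc 3-Sat} in time $O(2^{\delta_0m})$, which contradicts ETH.
\end{proof}

\subsection{Polynomial time approximation}

\begin{theorem}
\label{theorem:polytime}
Suppose that a polynomial time algorithm approximates the bandwidth of $N$-vertex caterpillars of maximum degree three with ratio $\rho(N)$.
\begin{enumerate}
\item If $\rho(N)=o(\log N/\log\log N)$, then $\NP\subseteq\SUBEXP$.
\item If $\rho(N)=O((\log N)^{1-\delta})$ for some $\delta\in(0,1)$, then $\NP\subseteq\QP$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:sat} with $k=m$, {\sc Chained Multicolored Clique} is $\NP$-hard when $k$ is part of the input. Apply Theorem~\ref{theorem:reduction} to a large instance with $n$ vertices and some $R\le n$. Then $N\ge n$ and $\log N\le cR\log n$ for an absolute constant $c\ge1$. If $\rho(N)\le R$, we can decide the instance in time $2^{O(R\log n)}$ by comparing the output of the algorithm with $Rb$.

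For the first part, fix any $\delta\in(0,1)$ and take $R=\lceil n^\delta\rceil$. The function $x/\log x$ is increasing for $x\ge3$, so
\[
\frac{\log N}{\log\log N}\le\frac{cR\log n}{\log(cR\log n)}\le\frac{cR}{\delta}.
\]
Hence $\rho(N)=o(R)$, and the instance is decided in time $2^{O(n^\delta\log n)}$. Since $\delta$ is arbitrary, $\NP\subseteq\SUBEXP$.

For the second part, take $R=\lceil(\log n)^{1/\delta}\rceil$. Then $\log N\le cR^{1+\delta}$, so $\rho(N)=O(R^{1-\delta^2})=o(R)$. The instance is decided in quasi-polynomial time.
\end{proof}

Feige and Talwar~\cite{FeigeT09} compute in polynomial time a layout of any $N$-vertex caterpillar whose bandwidth is $O(\log N/\log\log N)$ times the optimum. Together with Theorem~\ref{theorem:polytime}, this gives the following.

\begin{corollary}
Unless $\NP\subseteq\SUBEXP$, the order of growth $\log N/\log\log N$ is optimal for the ratio of a polynomial time algorithm for {\sc Bandwidth} on caterpillars.
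\end{corollary}

\section{Conclusion}
\label{section:conclusion}

We close with three questions that our reduction leaves open.

\subsection{Growing gaps and $\XNLP$}
The size of our caterpillar is polynomial in $n$ only when $R$ is constant. For this reason, Theorem~\ref{theorem:eth} needs ETH. Is {\sc $\rho$-Gap Bandwidth} $\XNLP$-hard, or at least $\mathrm W[1]$-hard, for some function $\rho(b)$ that tends to infinity?

\subsection{The best parameterized ratio}
By Theorem~\ref{theorem:eth} and~\cite{DregiL14}, the best ratio that a fixed parameter algorithm can achieve on caterpillars is polynomial in $b$ under ETH, with an exponent between $1/2$ and $3$. We do not know this exponent. For trees and for general graphs, we do not know whether any polynomial ratio can be achieved.

\subsection{Beyond caterpillars}
Theorem~\ref{theorem:polytime} applies to all graph classes that contain the caterpillars of maximum degree three. For general graphs, however, the known algorithms have larger polylogarithmic ratios~\cite{DunaganV01}. In view of~\cite{FeigeT09}, a stronger lower bound would have to use graphs that are not caterpillars.

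\begin{thebibliography}{99}

\bibitem{BGNS}
H.~L. Bodlaender, C.~Groenland, J.~Nederlof, and C.~M.~F. Swennenhuis.
Parameterized problems complete for nondeterministic FPT time and logarithmic space.
\emph{Information and Computation}, 300, 2024. arXiv:2105.14882.

\bibitem{CLN26}
M.~Chudnovsky, D.~Lokshtanov, and E.~Nevo.
Forbidden subgraphs of graphs with low bandwidth.
arXiv:2609.01949, 2026.

\bibitem{ChungS89}
F.~R.~K. Chung and P.~D. Seymour.
Graphs with small bandwidth and cutwidth.
\emph{Discrete Mathematics}, 75:113--119, 1989.

\bibitem{DregiL14}
M.~S. Dregi and D.~Lokshtanov.
Parameterized complexity of bandwidth on trees.
In \emph{Proc.\ ICALP}, 2014. arXiv:1404.7810.

\bibitem{DubeyFU11}
C.~Dubey, U.~Feige, and W.~Unger.
Hardness results for approximating the bandwidth.
\emph{Journal of Computer and System Sciences}, 77:62--90, 2011.

\bibitem{DunaganV01}
J.~Dunagan and S.~Vempala.
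On Euclidean embeddings and bandwidth minimization.
In \emph{Proc.\ RANDOM-APPROX}, 2001.

\bibitem{ElberfeldST15}
M.~Elberfeld, C.~Stockhusen, and T.~Tantau.
On the space and circuit complexity of parameterized problems: Classes and completeness.
\emph{Algorithmica}, 71:661--701, 2015.

\bibitem{FeigeT09}
U.~Feige and K.~Talwar.
Approximating the bandwidth of caterpillars.
\emph{Algorithmica}, 55:190--204, 2009.

\bibitem{IPZ01}
R.~Impagliazzo, R.~Paturi, and F.~Zane.
Which problems have strongly exponential complexity?
\emph{Journal of Computer and System Sciences}, 63:512--530, 2001.

\bibitem{Monien86}
B.~Monien.
The bandwidth minimization problem for caterpillars with hair length 3 is NP-complete.
\emph{SIAM Journal on Algebraic and Discrete Methods}, 7:505--512, 1986.

\bibitem{Papadimitriou76}
C.~H. Papadimitriou.
The NP-completeness of the bandwidth minimization problem.
\emph{Computing}, 16:263--270, 1976.

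\bibitem{PilipczukW18}
M.~Pilipczuk and M.~Wrochna.
On space efficiency of algorithms working on structural decompositions of graphs.
\emph{ACM Transactions on Computation Theory}, 9(4), 2018.

\bibitem{Saxe80}
J.~B. Saxe.
Dynamic-programming algorithms for recognizing small-bandwidth graphs in polynomial time.
\emph{SIAM Journal on Algebraic and Discrete Methods}, 1:363--369, 1980.

\bibitem{Unger98}
W.~Unger.
The complexity of the approximation of the bandwidth problem.
In \emph{Proc.\ FOCS}, pages 82--91, 1998.

\end{thebibliography}

\end{document}
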